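\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rk}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheor{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Random compositions of analytic cocycles]{Continuity of the Lyapunov exponents for random compositions of analytic multi-frequency quasiperiodic $GL(m,\C)$ cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
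Continuity theorems for Lyapunov exponents are available for analytic quasiperiodic cocycles and, by unrelated methods, for products of independent random matrices. We treat the model which contains both: independent random compositions of analytic quasiperiodic cocycles. We prove that all the exponents are continuous at every compactly supported law with ergodic base dynamics, in every torus and matrix dimension, with no irreducibility or arithmetic hypothesis. In particular, the exponents of an invertible analytic cocycle over an ergodic translation are stable under arbitrary small i.i.d.\ noise in both the cocycle and the frequency.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Lyapunov exponents of quasiperiodic cocycles composed at random. Let $\T^d=\R^d/\Z^d$ and fix $\rho>0$. A \emph{letter} is a pair $g=(\omega,A)$, where $\omega\in\T^d$ and $A$ is a bounded holomorphic $m\times m$ matrix function on the strip
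\[
\T^d_\rho=\{z\in\C^d/\Z^d:|\Im z_j|<\rho\text{ for all }j\}
\]
which is invertible at every point of $\T^d$. It acts on $\T^d\times\C^m$ by $(x,v)\mapsto(x+\omega,A(x)v)$. The distance between two letters is $\norm{\omega-\omega'}+\sup_{\T^d_\rho}\norm{A-A'}$.

Let $\nu$ be a compactly supported probability measure on the space of letters, and let $w=(g_1,g_2,\dots)$ be a word of independent letters $g_j=(\omega_j,A_j)$ with law $\nu$. Put
\[
x_j=x+\omega_1+\dots+\omega_j,\qquad P_{i,j}=A_j(x_{j-1})\cdots A_{i+1}(x_i),\qquad P_n=P_{0,n}.
\]
We take $x$ uniformly distributed and independent of $w$. The symbols $\PP,\E$ refer to all random variables, including $x$, while $\PP_w,\E_w$ refer to the letters only. The Lyapunov exponents $\lambda_1(\nu)\ge\dots\ge\lambda_m(\nu)$ are defined by
\begin{equation}\label{eq:def}
\lambda_1(\nu)+\dots+\lambda_k(\nu)=\lim_{n\to\infty}\frac1n\,\E\ln\norm{\wedge^kP_n}.
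\end{equation}
We call a law $\mu$ \emph{ergodic} if
\[
\hat\mu(k):=\int e^{2\pi ik\cdot\omega}\,d\mu\ne1\qquad\text{for all }k\in\Z^d\setminus\{0\}.
\]
This says that the frequencies in $\supp\mu$ generate a dense subgroup of $\T^d$, and it is equivalent to ergodicity of the base dynamics \cite{CDK1}. We write $\nu_i\to\mu$ if the measures converge weakly and $\sup_{g\in\supp\nu_i}\dist(g,\supp\mu)\to0$. This is the topology used in \cite{BV,AEV}.

The two extreme cases of this model have separate histories. If $\nu$ is a point mass, it is a single analytic quasiperiodic cocycle. Goldstein and Schlag \cite{GS} introduced the Avalanche Principle to study the regularity of its exponent at Diophantine frequencies. For Schr\"odinger cocycles, continuity jointly in energy and frequency is due to Bourgain and Jitomirskaya \cite{BJ} for $d=1$ and to Bourgain \cite{Bo} for every $d$. Powell \cite{P1,P2} extended Bourgain's theorem to $M(2,\C)$ cocycles and obtained a pointwise modulus of continuity. Larger matrices were treated by Avila, Jitomirskaya and Sadel \cite{AJS} for $d=1$, and by Duarte and Klein \cite{DK} for a fixed Diophantine frequency.

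If instead the matrices do not depend on $x$, we have an i.i.d.\ product. Here continuity without irreducibility is due to Bocker-Neto and Viana \cite{BV} for $m=2$ and to Avila, Eskin and Viana \cite{AEV} for every $m$. Pointwise moduli are given in \cite{TV,Ba}.

Less is known between these extremes. Bezerra and Poletti \cite{BP} proved that generic random products of $SL(2,\R)$ cocycles are continuity points. Cai, Duarte and Klein developed the general model, motivated by J.~You's question of whether the exponent of a quasiperiodic cocycle is stable under random noise. They obtained upper semicontinuity \cite{CDK1}, a Furstenberg theory under irreducibility hypotheses \cite{CDK2}, and H\"older continuity under additional non-degeneracy assumptions \cite{CDK3}. Irreducibility fails in the zero-noise limit, since a single cocycle with distinct exponents preserves its Oseledets bundles.

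Our main result settles the continuity problem for analytic letters.

\begin{theorem}\label{thm:main}
Let $d,m\ge1$, and let $\mu$ be a compactly supported ergodic law. If $\nu_i$ are compactly supported laws with $\nu_i\to\mu$, then
\[
\lambda_k(\nu_i)\to\lambda_k(\mu),\qquad k=1,\dots,m.
\]
\end{theorem}

\begin{remark}
The laws $\nu_i$ need not be ergodic. Their frequencies may be random, Liouville or rational, and they may have atoms of arbitrarily small weight.
\end{remark}

\begin{remark}
Each of the following hypotheses is needed. Without convergence of the supports there is Kifer's counterexample \cite{Ki}. For $C^\infty$ letters there are the counterexamples of Wang and You \cite{WY}. For singular letters continuity fails already for constant matrices \cite[Section 1]{AEV}. As for ergodicity, $\operatorname{diag}(e^{\cos2\pi x},e^{-\cos2\pi x})$ has top exponent $2/\pi$ at $\omega=0$ and $0$ at every irrational $\omega$.
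\end{remark}

Taking $\mu$ to be a point mass answers the stability question in the analytic category.

\begin{corollary}\label{cor:noise}
Let $(\omega,A)$ be a letter with $k\cdot\omega\notin\Z$ for all $k\in\Z^d\setminus\{0\}$. Let $\nu_\varepsilon$ be any compactly supported law carried by its $\varepsilon$-neighborhood. Then the exponents of $\nu_\varepsilon$ converge to those of $(\omega,A)$ as $\varepsilon\to0$.

In particular, let $v$ be real analytic on $\T^d$, let $(\alpha_n,q_n)\in\R^d\times\R$ be a bounded i.i.d.\ sequence, and consider
\[
(H_\varepsilon\psi)_n=\psi_{n+1}+\psi_{n-1}+(v(x_n)+\varepsilon q_n)\psi_n,\qquad x_{n+1}=x_n+\omega+\varepsilon\alpha_n.
\]
The Lyapunov exponent of $H_\varepsilon$ converges to that of $H_0$, uniformly on compact sets of energies.
\end{corollary}

The uniformity follows by letting the energy vary along the sequence in Theorem \ref{thm:main}. Stability under absolutely continuous matrix noise goes back to Ledrappier and Young \cite{LY}; here the noise may be Bernoulli, and it may act on the frequency alone. For $d=1$ the corollary can also be approached through the dominated splittings of \cite{AJS}, but these need not exist for $d\ge2$ \cite{DK2}.

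Our scheme is that of \cite{P2}, which descends from \cite{GS,BJ,Bo}. Hypotheses are imposed only on the reference system and are passed to the perturbation at a finite scale, so that its frequencies are known to be non-resonant only up to a finite order. An Avalanche Principle induction then controls all larger scales. In \cite{P2} this induction is fed by a large deviation theorem, which comes from the almost invariance of $n^{-1}\ln\norm{P_n}$ under translation of $x$. For a fixed random word there is no such invariance.

We replace the large deviation theorem by an inequality which improves itself from one scale to the next. Cancellations on a small set of phases are controlled by a BMO estimate, in the spirit of \cite{BGS,Br}. Words which lose growth on much of the torus need two further estimates. One is a zero-one law, valid at all but boundedly many scales. The other bounds the influence of a single letter by means of the Monge--Amp\`ere energy. The latter is a higher-dimensional relative of the energy method of Avila, Eskin and Viana (see \cite[Chapter 10]{V}), and it uses an integration by parts due to B\l ocki \cite{Bl}. None of the continuity theorems quoted above is used.

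Section \ref{sec:prelim} contains the estimates on plurisubharmonic functions and the Avalanche Principle. In Section \ref{sec:finite} we pass information from $\mu$ to nearby laws at a finite scale. Section \ref{sec:words} bounds the probability of words which lose growth. In Section \ref{sec:cont} we carry out the induction and prove Theorem \ref{thm:main}.

\section{Preliminaries: plurisubharmonic functions and the Avalanche Principle}\label{sec:prelim}

Fix $\nu_i\to\mu$ as in Theorem \ref{thm:main}. The phrase ``$\nu$ close to $\mu$'' means $\nu=\nu_i$ with $i$ large. Until the last proof of the paper we assume
\begin{equation}\label{eq:gap}
m\ge2,\qquad\lambda_1(\mu)=0>\lambda_2(\mu),
\end{equation}
and we put $\gamma=\min(1,-\lambda_2(\mu)/2)$.

The union of all the supports is compact. After decreasing $\rho$, we may therefore fix $M\ge1$ such that $\norm{A(z)^{\pm1}}\le e^M$ on $\T^d_\rho$ for every letter which occurs. Constants $C,c>0$ depend only on $d,m,\rho,M,\gamma$, unless a subscript indicates more. A \emph{scale} is a power of $2$, and $b=1/(d+1)$. For the law $\nu$ we write
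\begin{gather*}
u_n(x,w)=\frac1n\ln\norm{P_n},\qquad\bar u_n(x)=\E_wu_n,\qquad\Phi_n(w)=\int_{\T^d}u_n\,dx,\\
L_n=\E u_n,\qquad V_n=\E(u_n-\bar u_n)^2,\qquad D_n=\big(\E(\bar u_n(x_n)-\bar u_n(x))^2\big)^{1/2}.
\end{gather*}
The functions $u_n(\cdot,w)$ and $\bar u_n$ are continuous, plurisubharmonic and bounded by $M$ on $\T^d_\rho$. Also $L_{2n}\le L_n$, and the variance of $\Phi_n$ is at most $V_n$.

The first lemma is a variant of the splitting lemma of \cite{BGS}. What matters to us is that the bound is proportional to $\norm f_1$.

\begin{lemma}\label{lem:bmo}
Let $f_1,f_2,f_3$ be continuous plurisubharmonic functions on $\T^d_\rho$ with $|f_i|\le M$ and $\norm{f_i}_{L^1(\T^d)}\le\eta$. If $f=\sum t_if_i$ with $t_i\in[-1,1]$, then
\[
\norm f_{L^2(\T^d)}^2\le C\eta^b\norm f_{L^1(\T^d)}.
\]
\end{lemma}

\begin{proof}
We may assume that $R=\eta^b$ is small. Note that $\eta R^{-d}=R$. Let $u$ be one of the $f_i$.

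In one variable, compare $u^+$ with the harmonic function having the same boundary values on the annulus between $\Im z=0$ and $\Im z=\pm\rho/2$. At height $\pm2R$, this bounds $u^+$ by $CR$ plus its integral over the real circle against a positive kernel of mass at most $1$ and size at most $C/R$. Doing this in each variable and using the maximum principle, we get
\[
u(z)\le CR+C\eta R^{-d}\le CR\qquad\text{if }|\Im z_j|\le2R\text{ for all }j.
\]
Fix $x\in\T^d$ and let $s(r)$ be the maximum of $u$ on the polydisc with center $x$ and radius $r$. Then $s(2R)\le CR$, while $s(R)\ge-R$ by the $L^1$ bound. Since $s$ is convex in $\ln r$, we have $s(2r)-s(r)\le CR$ for all $r\le R$.

If $v\le0$ is subharmonic on $|z|<2$ and $|z_0|\le1$, the Riesz representation and Harnack's inequality give $\int_{-1}^1|v|\le C|v(z_0)|$. Apply this in each variable to $u-s(2r)$, starting from a point where $s(r)$ is attained. It shows that the mean of $|u-s(2r)|$ over $x+[-r,r]^d$ is at most $CR$. On cubes with $r>R$, the mean of $|u|$ is at most $R$. Hence $t:=\norm f_1+\norm f_{BMO}\le CR$.

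Finally, take the Calder\'on--Zygmund decomposition of $|f|$ at height $t$. Its cubes $Q$ have total measure at most $\norm f_1/t$, and $\int_Qf^2\le Ct^2|Q|$ by the John--Nirenberg inequality. Outside these cubes $|f|\le t$. Thus $\norm f_2^2\le Ct\norm f_1$.
\end{proof}

The next lemma is the only place where resonances of the frequencies enter.

\begin{lemma}\label{lem:drift}
For every $\delta>0$ there is $n_*$ such that, for $\nu$ close to $\mu$, the sum of $D_n$ over all scales $n\ge n_*$ is at most $\delta$.
\end{lemma}

\begin{proof}
Let $t_k=|1-\hat\nu(k)|$, and let $F_n(k)$ be the Fourier coefficients of $\bar u_n$. We have $|\E_w\bar u_n(x_1)-\bar u_n(x)|\le2M/n$, so $t_k|F_n(k)|\le2M/n$. By Parseval's identity,
\[
D_n^2=\sum_k2|F_n(k)|^2\big(1-\Re\,\hat\nu(k)^n\big).
\]
The term indexed by $k$ is at most $C\min(nt_k,(nt_k)^{-1})$, and it vanishes if $t_k=0$.

A bounded subharmonic function on an annulus has Fourier coefficients $O(1/|k|)$ on the middle circle \cite[Chapter 4]{BoBook}. Using this in each variable gives $\sum_{|k|\ge R}|F_n(k)|^2\le C/R$, where $|k|$ is the maximum norm. So $D_n\le C\sum_RD_{n,R}$, where $R$ runs over the powers of $2$ and
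\[
D_{n,R}=\min\Big(R^{-1/2},\sum_{R\le|k|<2R}\min\big(nt_k,(nt_k)^{-1}\big)^{1/2}\Big).
\]

We claim that the numbers $t_k$, $0<|k|<2R$, lie in at most $C\ln(2R)$ intervals of the form $[\tau,(CR)^{2d}\tau]$. First,
\[
\sqrt{t_{k+k'}}\le\sqrt{t_k}+\sqrt{t_{k'}}.
\]
This follows from $1-zz'=(1-z)+(1-z')-(1-z)(1-z')$, the Cauchy--Schwarz inequality, and $\int|1-e^{2\pi ik\cdot\omega}|^2d\nu\le2t_k$.

List the vectors $k$ in order of increasing $t_k$, and mark those which are not in the group generated by their predecessors. At each marked vector, either the rank of the group increases or its covolume is at least halved. The covolumes lie between $1$ and $(CR)^d$, so at most $C\ln(2R)$ vectors are marked.

Write an unmarked $k$ as a shortest sum of earlier marked vectors and their negatives. By Steinitz's rearrangement lemma, these summands together with $-k$ can be ordered so that all partial sums have norm at most $2dR$. By minimality the partial sums are distinct, so there are at most $(CR)^d$ summands. Thus $\tau\le t_k\le(CR)^{2d}\tau$, where $\tau$ is the value of $t$ at the last marked vector before $k$. This proves the claim.

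It follows that at most $C\ln^2(2R)$ scales $n$ satisfy $R^{-2d-1}\le nt_k\le R^{2d+1}$ for some $k$ with $R\le|k|<2R$. For these we use $D_{n,R}\le R^{-1/2}$. Over the other scales we sum a geometric series for each $k$. This gives
\[
\sum_nD_{n,R}\le CR^{-1/2}\ln^2(2R)
\]
for every $\nu$. Choose $R_0$ so that the terms with $R\ge R_0$ contribute at most $\delta/2$. By ergodicity of $\mu$, the finitely many remaining $t_k$ are bounded away from zero for $\nu$ close to $\mu$. Their contribution from $n\ge n_*$ is at most $\delta/2$ if $n_*$ is large.
\end{proof}

We need the Avalanche Principle \cite{GS} only for four matrices.

\begin{lemma}\label{lem:ap}
Let $\epsilon>0$ be small. Suppose that $G_1,\dots,G_4\in GL(m,\C)$ satisfy $\norm{\wedge^2G_i}\le\epsilon^4\norm{G_i}^2$ and $\norm{G_{i+1}G_i}\ge\epsilon\norm{G_{i+1}}\norm{G_i}$. Then
\[
\norm{G_4G_3G_2G_1}\norm{G_2}\norm{G_3}\ge\tfrac12\norm{G_4G_3}\norm{G_3G_2}\norm{G_2G_1}.
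\]
\end{lemma}

\begin{proof}
Normalize $\norm{G_i}=1$. Each $G_i$ is within $\epsilon^4$ of a matrix of rank one and norm one. For such matrices the norm of the full product equals the product of the three norms on the right. The error is $O(\epsilon^4)$, while the main term is at least $\epsilon^3$.
\end{proof}

\section{Finite-scale estimates}\label{sec:finite}

We begin with a uniform upper bound of a familiar kind; compare \cite{CDK1}.

\begin{lemma}\label{lem:upper}
For every $\delta>0$ there is $n_0$ such that, for $\nu$ close to $\mu$ and all integers $n\ge n_0$,
\[
\PP\big(\norm{P_n}>e^{\delta n}\text{ or }\norm{\wedge^2P_n}>e^{-\gamma n}\big)\le n^{-3},\qquad\E u_n^+\le2\delta.
\]
In particular, $\E|u_n|\le4\delta-L_n$.
\end{lemma}

\begin{proof}
First work with $\mu$, and choose $k$ with $L_k<\delta/4$. Cutting a product into blocks of length $k$ and averaging over the $k$ possible offsets gives
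\[
\bar u_l(x)\le\frac1l\sum_{j<l}\E_w\bar u_k(x_j)+\frac{Ck}l.
\]
For continuous $f$, the averages $l^{-1}\sum_{j<l}\E_wf(x_j)$ converge uniformly to $\int f$, because by ergodicity this holds for characters. So $\sup_x\bar u_l<\delta/2$ for some $l$. By weak convergence and equicontinuity, this persists for $\nu$ close to $\mu$.

Now cut $P_n$ into blocks of length $l$. Given $x$ and the earlier letters, the logarithm of the norm of each block has mean at most $\delta l/2$. Azuma's inequality shows that $\PP(u_n>\delta)$ decays exponentially, uniformly in $\nu$. The same argument applies to $\wedge^2P_n$, whose top exponent under $\mu$ is at most $-2\gamma$. The remaining assertions follow because $|u_n|\le M$.
\end{proof}

The next lemma says that no single letter, however rare, destroys growth when it is inserted in a typical word. It is here that convergence of the supports is essential. Let $P^g_{2h+1}$ denote the product $P_{2h+1}$ with the middle letter $g_{h+1}$ replaced by $g$.

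\begin{lemma}\label{lem:insert}
Let $\delta>0$, and fix a sufficiently large $h$. For $\nu$ close to $\mu$,
\[
\sup_{g\in\supp\nu}\PP\big(\norm{P^g_{2h+1}}<e^{-\gamma h/4}\big)\le\delta.
\]
\end{lemma}

\begin{proof}
We first work with $\mu$ and two-sided words $(w^-,w^+)$. By Oseledets' theorem and \eqref{eq:gap}, there are a unit vector $e(x,w^-)$ spanning the fastest direction and a unit covector $e^*(x,w^+)$ annihilating the slower directions. Both are equivariant up to scalars, and $e^*e\ne0$ almost surely. Define the subspaces
\[
F(x)=\{v:e^*(x,w^+)v=0\text{ for almost every }w^+\}.
\]
Equivariance gives $A(x)F(x)\subset F(x+\omega)$ for almost every $(x,g)$. The dimensions of the two sides have the same integral, so equality holds. Since translation is continuous in measure, equality then holds for \emph{every} $g\in\supp\mu$ and almost every $x$.

We claim that, for almost every $x$ and all $v\notin F(x)$, we have $e^*v\ne0$ almost surely. Put
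\[
p(x)=\sup_{v\notin F(x)}\PP_w(e^*v=0).
\]
This probability is upper semicontinuous in $v$, and the supremum may be taken over the unit sphere of $F(x)^\perp$. Hence $p(x)<1$. If $v\notin F(x)$, then $P_jv\notin F(x_j)$, so
\[
\PP_w(e^*v=0\mid g_1,\dots,g_j)\le p(x_j).
\]
By L\'evy's zero-one law, $p(x_j)\to1$ almost surely on the event $e^*v=0$. Each $x_j$ is uniformly distributed, so Fatou's lemma gives $\PP(p(x_j)\to1)=0$. The claim follows.

Almost surely $e\notin F(x)$. Therefore, for every $g\in\supp\mu$,
\[
Y_g=|e^*(x+\omega,w^+)A(x)e(x,w^-)|>0\quad\text{almost surely.}
\]
The map $g\mapsto Y_g$ is continuous in probability. By compactness, $\sup_g\PP(Y_g<t)\to0$ as $t\to0$.

The norm of $P^g_{2h+1}$ is at least the product of $Y_g$, the expansion of $e$ over the preceding $h$ letters, and the expansion of $e^*$ over the following $h$ letters. The last two factors have laws independent of $g$ and are $e^{o(h)}$ in probability. Thus, for large $h$,
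\[
\sup_{g\in\supp\mu}\PP\big(\norm{P^g_{2h+1}}<2e^{-\gamma h/4}\big)\le\delta/2.
\]

To pass to $\nu$, take a continuous $\psi$ with values in $[0,1]$, equal to $1$ below $e^{-\gamma h/4}$ and to $0$ above $2e^{-\gamma h/4}$. The functions $g\mapsto\E\psi(\norm{P^g_{2h+1}})$ formed with the laws $\nu_i$ are equicontinuous and converge to the one formed with $\mu$. Every letter of $\supp\nu_i$ is close to $\supp\mu$, and the lemma follows.
\end{proof}

\section{Large deviations: words which lose growth}\label{sec:words}

We now fix the setting of the induction. Let $0<\beta\le\kappa$, where $\kappa$ is small, and put $\delta=\beta^{1+b}$. Choose $h\ge\max(n_0,1/\delta)$ as in Lemma \ref{lem:insert}, and then a scale $n_1\ge\max(n_*,h\delta^{-3})$. Take $\nu$ so close to $\mu$ that Lemmas \ref{lem:drift}, \ref{lem:upper} and \ref{lem:insert} apply and
\begin{equation}\label{eq:start}
L_{n_1}\ge L_{2n_1}\ge-\delta.
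\end{equation}
This is possible because $L_n\ge0$ for the law $\mu$. The induction hypothesis is that
\begin{equation}\label{eq:hyp}
N\ge2n_1\text{ is a scale with }L_N\ge-\beta.
\end{equation}
No constant below depends on $\beta$, $h$, $n_1$, $N$ or $\nu$. Since $h\ge1/\kappa$, making $\kappa$ small also makes $h$ and $n_1$ large.

The goal of this section is the following estimate. Chebyshev's inequality would give it with a large constant in front of $V_{2n}$, and we need a small one.

\begin{proposition}\label{prop:words}
For every $\eta\in(0,1)$ there are $\kappa>0$ and $C_\eta$ such that the following holds under \eqref{eq:hyp}. There are numbers $a_n\ge0$, indexed by scales, with $\sum a_n\le C_\eta$, such that all but at most $C_\eta$ of the scales $n\in[n_1,N]$ satisfy $n\le N/8$ and
\[
\PP_w(\Phi_n<-\eta)\le\eta V_{2n}+a_n(\delta+|L_n|)+\frac1n.
\]
\end{proposition}

We use one random covector to describe the future at all scales. Let $T$ be uniform on the integers in $(N/2,N]$, and let $\zeta$ be a uniformly distributed unit row vector, both independent of everything else. For $0\le j\le N/2$ put
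\[
\xi_j=\frac{\zeta P_{j,T}}{|\zeta P_{j,T}|},\qquad\xi=\xi_0,\qquad Z_j=\ln|\xi_jP_j|,
\]
so that $\xi=e^{-Z_j}\xi_jP_j$. For an invertible matrix $B$, define
\[
\varphi_x(B)=\E\big(\ln|\xi B|\;\big|\;x\big).
\]
Let $\mathcal B_n$ be the set of measurable maps $B:\T^d\to GL(m,\C)$ with $\norm{B(x)^{\pm1}}\le e^{Mn}$.

\begin{lemma}\label{lem:cov}
For $h\le j\le\kappa N$ we have $\E|Z_j|\le C\kappa j$. Consequently, the event
\[
\mathcal R_j=\big\{Z_j\ge-\gamma j/4,\ \norm{P_j}\le e^{\delta j},\ \norm{\wedge^2P_j}\le e^{-\gamma j}\big\}
\]
has probability at least $1-C\kappa$. On this event, every matrix $B$ with $m$ rows satisfies
\begin{equation}\label{eq:rankone}
\norm{P_jB}\le e^{\delta j}|\xi B|+e^{-3\gamma j/4}\norm B.
\end{equation}
\end{lemma}

\begin{proof}
The sequence $s(t)=\E\ln|\zeta P_t|$ has increments bounded by $M$ and equals $tL_t+O(1)$. Telescoping gives
\[
\E Z_j=\E\big(s(T)-s(T-j)\big)=j(2L_N-L_{N/2})+O(j^2/N)\ge-C\kappa j.
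\]
Also $Z_j\le\ln\norm{P_j}$, so $\E Z_j^+\le2\delta j$. This proves the first assertion. The second follows from Markov's inequality and Lemma \ref{lem:upper}.

For a unit row vector $\sigma$, the component of $\sigma P_j$ orthogonal to $\xi$ has length $|\sigma P_j\wedge\xi|\le e^{-Z_j}\norm{\wedge^2P_j}$. This gives \eqref{eq:rankone}.
\end{proof}

The next lemma is a quantitative form of the zero-one law in the proof of Lemma \ref{lem:insert}.

\begin{lemma}\label{lem:conc}
Let $\theta>0$, and let $\kappa$ be sufficiently small in terms of $\theta$. All but at most $C_\theta$ of the scales $n\in[n_1,\kappa N]$ satisfy
\begin{equation}\label{eq:conc}
\E\big|\ln|\xi B(x)|-\varphi_x(B(x))\big|\le\theta n\qquad\text{for all }B\in\mathcal B_n.
\end{equation}
\end{lemma}

\begin{proof}
For a matrix $\Xi$, let $\rk_t\Xi$ be the number of its singular values which are at least $e^{-t}$. Let $R(q,t)$ be the expectation of $\rk_t\Xi$ when the rows of $\Xi$ are $q$ copies of $\xi$, with the same $x$ and independent given $x$. Then $0\le R\le m$, and $R$ is nondecreasing in both variables.

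\emph{Choice of scales.} Let $\varepsilon$ be small in terms of $\theta$, with $1/\varepsilon$ an integer. Put
\[
q_0=1/\varepsilon,\qquad q_{i+1}=2q_i^2,\qquad Q=q_{1/\varepsilon},\qquad J=Q/\varepsilon,\qquad K=\lceil16M/\gamma\rceil.
\]
For a scale $n\ge n_1$ put $t_-=\lfloor\varepsilon nK^{-J}\rfloor$ and $t_+=10Mn$. If $\kappa$ is small, then $t_-\ge h$. As $n$ varies, the intervals $[t_-,t_+]$ have overlap bounded in terms of $\varepsilon$. By monotonicity, all but $C_\theta$ scales therefore satisfy
\[
R(q,t_+)-R(q,t_-)\le Q^{-2}\qquad\text{for all }q\le Q.
\]
Fix such a scale $n\le\kappa N$. By the pigeonhole principle there are $q=q_i$ with $i<1/\varepsilon$, and $q'\in[q^2,2q^2)$, such that
\[
R(2q^2,t_-)-R(q,t_-)\le m\varepsilon,\qquad R(q'+1,t_-)-R(q',t_-)\le m/q^2.
\]

\emph{A subspace which almost contains $\xi$.} Let $\Xi$ have $q'$ rows as above, independent of $\xi$ given $x$. Put $k=\rk_{t_-}\Xi\ge1$. Let $S$ be the space of row vectors spanned by the first $k$ singular directions of $\Xi$, and let $\Pi$ be the orthogonal projection onto $S$.

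With probability at least $1-(m+1)/q^2$, the matrix $\Xi$ with the row $\xi$ appended has $\rk_{t_+}=k$. It is then within $e^{-t_+}$ of a matrix whose row space $S'$ has dimension $k$. Each unit vector of $S$ has the form $a\Xi$ with $|a|\le e^{t_-}$, so it lies within $e^{t_--t_+}$ of $S'$. As $\dim S=\dim S'$, the same holds with $S$ and $S'$ interchanged. Thus
\begin{equation}\label{eq:inS}
\PP\big(\dist(\xi,S)>e^{-8Mn}\big)\le(m+1)/q^2.
\end{equation}

\emph{Copies with a common beginning.} Let $j=K^lt_-$ with $0\le l<J$, so that $h\le j\le\varepsilon n$. Take copies $\xi^{(1)},\dots,\xi^{(q)}$ of $\xi$ which share $x$ and the first $j$ letters, and are otherwise independent of each other and of $\Xi$. Let $\Xi'$ be the matrix with these rows. We claim that, outside probability $C(\varepsilon+Q\kappa)$,
\begin{enumerate}
\item[(a)] $\dist(\xi^{(i)},S)\le e^{-8Mn}$ for all $i$;
\item[(b)] $|\xi^{(1)}\wedge\xi^{(i)}|\le e^{-\gamma j/2}$ for all $i$;
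\item[(c)] $\rk_{3Mj}\Xi'=k$.
\end{enumerate}
Property (a) follows from \eqref{eq:inS}, and (b) holds when $\mathcal R_j$ holds for every copy.

For (c), let $\Xi''$ have rows $\xi_j^{(i)}$. We obtain $\Xi'$ from $\Xi''P_j$ by multiplying each row by a number at least $e^{-Mj}$. So $\rk_{3Mj}\Xi'\ge\rk_{t_-}\Xi''$. The rows of $\Xi''$ are independent copies of $\xi$ at the uniformly distributed point $x_j$, except that $T$ is replaced by $T-j$. This changes the law of each row by at most $2\kappa$ in total variation. Hence
\[
\E\rk_{3Mj}\Xi'\ge R(q,t_-)-CQ\kappa\ge\E k-C(\varepsilon+Q\kappa).
\]
On the event (a) we have $\rk_{3Mj}\Xi'\le k$. Ranks are integers between $0$ and $m$, so (c) follows.

\emph{Conclusion.} Fix $B=B(x)$ in $\mathcal B_n$ and put
\[
Y=\ln\norm{\Pi B}-\ln|\xi\Pi B|\in[0,\infty].
\]
Define $Y^{(i)}$ in the same way from $\xi^{(i)}$. It has the same law as $Y$.

Under (a) and (c), the $k$th singular value of $\Xi'\Pi$ is at least $\frac12e^{-3Mj}$. Thus $\norm{\Xi'\Pi B}\ge\frac12e^{-3Mj}\norm{\Pi B}$, and so $Y^{(i)}\le4Mj$ for some $i$. If $Y^{(i)}\le\gamma j/4$ for some $i$, then (b) gives
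\[
e^{-Y^{(1)}}\ge\tfrac12e^{-\gamma j/4}-e^{-\gamma j/2}\ge e^{-4Mj}.
\]
It follows that
\[
\PP(Y>4Mj)\le q\,\PP(\gamma j/4<Y\le4Mj)+C(\varepsilon+Q\kappa).
\]
The $J$ intervals $(\gamma j/4,4Mj]$ are disjoint, so $Y$ lies in one of them with probability at most $1/J$. Therefore $\PP(Y>4M\varepsilon n)\le C(\varepsilon+Q\kappa)$.

Outside the event in \eqref{eq:inS}, $\ln|\xi B|$ and $\ln|\xi\Pi B|$ differ by at most $1$. Moreover, $\ln|\xi B|$ and $\ln\norm{\Pi B}$ always lie in $[-Mn,Mn]$. Hence
\[
\E\big|\ln|\xi B|-\ln\norm{\Pi B}\big|\le C(\varepsilon+Q\kappa)n.
\]
Since $\Pi$ is independent of $\xi$ given $x$, the left side of \eqref{eq:conc} is at most twice this. Choose $\varepsilon$ small, and then $\kappa$.
\end{proof}

We next bound the influence of one letter. The bound involves a single integrable function for all scales, and this will make the numbers $a_n$ summable.

\begin{lemma}\label{lem:energy}
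There is a function $I\ge0$ on $\supp\nu$ with $\int I\,d\nu\le3M$ such that, for all $\varepsilon>0$, $n\ge1$, $B\in\mathcal B_n$ and $g=(\omega,A)\in\supp\nu$,
\[
\int_{\T^d}\big|\varphi_{x+\omega}(A(x)B(x))-\varphi_x(B(x))\big|\,dx\le\varepsilon n+C_\varepsilon(1+I(g)).
\]
\end{lemma}

\begin{proof}
Put $r=m-1$. Let $\mathcal H$ be the convex set of smooth plurisubharmonic functions $f$ on $\C^m\setminus\{0\}$ with $f(tv)=f(v)+\ln|t|$ for $t\in\C\setminus\{0\}$. It contains $o(v)=\ln|v|$. Differences of elements of $\mathcal H$ are functions on $\C\PP^r$, and $\Omega_f=dd^cf$ is a closed semipositive form there. We normalize $d^c$ so that any product of $r$ such forms has integral $1$.

\emph{The energy.} The Monge--Amp\`ere energy is
\[
E(f)=\frac1m\sum_{i=0}^r\int(f-o)\,\Omega_f^i\wedge\Omega_o^{r-i}.
\]
By Stokes' theorem, its first and second derivatives in a direction $q$ are
\[
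\int q\,\Omega_f^r\qquad\text{and}\qquad-r\int dq\wedge d^cq\wedge\Omega_f^{r-1}.
\]
The first formula shows that $|E(f)-E(f')|\le\sup|f-f'|$. It also shows that $E(f\circ A)-E(f)$ is independent of $f$, and hence equal to $E(o\circ A)$. So the functional $\mathcal E(f)=E((f+o)/2)$ satisfies
\begin{equation}\label{eq:equiv}
|\mathcal E(f\circ A)-\mathcal E(f)|\le2M\qquad\text{if }\norm{A^{\pm1}}\le e^M.
\end{equation}

For $f,f'\in\mathcal H$ put $q=f'-f$ and $\Theta=\Omega_o+\Omega_f+\Omega_{f'}$. Let $\mathcal I(f,f')$ be the amount by which $\mathcal E(f')$ lies below the tangent to $\mathcal E$ at $f$. By Taylor's formula,
\begin{equation}\label{eq:taylor}
\begin{split}
\mathcal I(f,f')&=\frac r4\int_0^1(1-t)\int dq\wedge d^cq\wedge\Omega_{(o+f+tq)/2}^{r-1}\,dt\\
&\ge c\int dq\wedge d^cq\wedge\Theta^{r-1}.
\end{split}
\end{equation}

\emph{Averages over ellipsoids.} Let $\langle f\rangle_B$ be the average of $f(Bv)$ over the unit sphere. We claim that, if $\norm{B^{\pm1}}\le e^{Mn}$, then
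\begin{equation}\label{eq:ellipsoid}
|\langle q\rangle_B-\langle q\rangle_{\mathrm{Id}}|\le\varepsilon n+C_\varepsilon\mathcal I(f,f').
\end{equation}
Put $o'=o\circ B^{-1}$, $p=o'-o$ and $\Theta'=\Omega_{o'}+\Omega_f+\Omega_{f'}$. The oscillation of $p$ is at most $2Mn$. So, for any product $S$ of $r-1$ of the semipositive forms just introduced,
\begin{equation}\label{eq:cln}
\int dp\wedge d^cp\wedge S=\int(p-\min p)(\Omega_o-\Omega_{o'})\wedge S\le Cn.
\end{equation}
For $0\le i\le r-1$ let
\[
J_i=\int dq\wedge d^cq\wedge\Theta^{r-1-i}\wedge(\Theta')^i.
\]
We have $\Theta'-\Theta=dd^cp$. Integrating by parts as in \cite{Bl}, we get for $i\le r-2$
\[
J_{i+1}-J_i=\int dq\wedge d^cp\wedge(\Omega_{f'}-\Omega_f)\wedge\Theta^{r-2-i}\wedge(\Theta')^i.
\]
Both $\Omega_f$ and $\Omega_{f'}$ are at most $\Theta$. The Cauchy--Schwarz inequality and \eqref{eq:cln} give $J_{i+1}\le J_i+C\sqrt{nJ_i}$. By induction, $J_i\le\varepsilon n+C_\varepsilon J_0$ for every $\varepsilon>0$. Finally,
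\[
\langle q\rangle_B-\langle q\rangle_{\mathrm{Id}}=\int q\,(\Omega_{o'}^r-\Omega_o^r)=-\sum_{i<r}\int dq\wedge d^cp\wedge\Omega_o^{r-1-i}\wedge\Omega_{o'}^i.
\]
The absolute value of this is at most $C\sum_i\sqrt{nJ_i}$. Together with \eqref{eq:taylor}, this proves \eqref{eq:ellipsoid}.

\emph{Application to the cocycle.} Consider the following elements of $\mathcal H$:
\[
f_x(v)=\E\big(\ln|P_Tv|\;\big|\;x\big),\qquad f_{x,g}=f_{x+\omega}\circ A(x),\qquad\bar f_x=\int f_{x,g}\,d\nu(g).
\]
The function $\bar f_x$ is $f_x$ with $T$ replaced by $T+1$, so $|\bar f_x-f_x|\le M$. Define $I(g)=\int\mathcal I(\bar f_x,f_{x,g})\,dx$. When we integrate in $g$, the linear term in $\mathcal I$ disappears. By \eqref{eq:equiv},
\begin{align*}
\int I\,d\nu&=\iint\big(\mathcal E(\bar f_x)-\mathcal E(f_{x,g})\big)\,dx\,d\nu\\
&\le3M+\iint\big(\mathcal E(f_x)-\mathcal E(f_{x+\omega})\big)\,dx\,d\nu=3M.
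\end{align*}

For any invertible $G$, the singular value decomposition shows that the spherical averages of $\ln|Gv|$ and $\ln|\zeta G|$ agree. Hence
\[
\langle f_x\rangle_B-\langle f_x\rangle_{\mathrm{Id}}=\varphi_x(B),\qquad\langle f_{x,g}\rangle_B-\langle f_{x,g}\rangle_{\mathrm{Id}}=\varphi_{x+\omega}(A(x)B)-\varphi_{x+\omega}(A(x)).
\]
The last term is bounded by $M$. Apply \eqref{eq:ellipsoid} to the pair $\bar f_x,f_{x,g}$ and integrate in $x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:words}]
We will choose $\theta$ small in terms of $\eta$, and then $\kappa$ small in terms of both. Let $n\in[n_1,\kappa N/2]$ be a scale for which \eqref{eq:conc} holds. This excludes at most $C_\eta$ scales.

Let $\mathcal F_j$ be generated by $g_1,\dots,g_j$. Given $\mathcal F_j$, the point $x_j$ is uniformly distributed, and for $j\le n$ the matrix $P_j$, as a function of $x_j$, belongs to $\mathcal B_n$. Put
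\[
X_j=\int_{\T^d}\varphi_{x_j}(P_j)\,dx,\qquad\tau=\min\{j:X_j<-\eta n/3\}.
\]
Then $X_0=0$ and $X_j\le j\Phi_j$. In particular, $\Phi_n<-\eta$ implies $\tau\le n$.

\emph{Step 1: large jumps.} We show that
\begin{equation}\label{eq:jump}
\PP_w\big(X_{j+1}-X_j<-\eta n/3\text{ for some }j<n\big)\le a_n(\delta+|L_n|),
\end{equation}
with $\sum a_n\le C_\eta$. Since $|X_j|\le Mj$, such a jump needs $j\ge h$. By Lemma \ref{lem:energy} it needs $I(g_{j+1})\ge c_\eta n$. Since $X_j\le j\Phi_j$, it also needs $H_j(g_{j+1})>\eta n/3$, where for $g=(\omega,A)$
\[
H_j(g)=\int_{\T^d}\big(\ln\norm{P_j}-\varphi_{x_j+\omega}(A(x_j)P_j)\big)\,dx.
\]
For fixed $g$, this is $\mathcal F_j$-measurable. We estimate it uniformly in $g\in\supp\nu$.

Write $A=A(x_j)$, $G=P_{j-h,j}$ and $W_j=\ln\norm{P_j}-\ln\norm{P_{j-h}}$. Choose a unit vector $v$ with $|P_jv|=\norm{P_j}$, and let $e=P_jv/|P_jv|$. Then $e=Ge'/|Ge'|$ for a unit vector $e'$ with $\ln|Ge'|\ge W_j$. Form $\xi$ at the point $x_j+\omega$ from new letters, and let $G'$ be the product of the first $h$ of them. Suppose that $\mathcal R_h$ holds for $\xi$, and that
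\begin{equation}\label{eq:past}
\begin{gathered}
W_j\ge-\gamma h/4,\qquad\norm G\le e^{\delta h},\qquad\norm{\wedge^2G}\le e^{-\gamma h},\\
\norm{G'AG}\ge e^{-\gamma h/4}.
\end{gathered}
\end{equation}
Apply \eqref{eq:rankone} to $G'$, and its transposed version to $G$. We obtain
\[
e^{-\gamma h/4}\le\norm{G'AG}\le e^{2\delta h}|\xi Ae|+2e^{M+\delta h-3\gamma h/4}.
\]
So $|\xi Ae|\ge e^{-h}$, and hence $\ln\norm{P_j}-\ln|\xi AP_j|\le h$. In every case this difference is at most $2Mn$. Therefore
\[
H_j(g)\le C\kappa n+2Mn\,\PP\big(\text{\eqref{eq:past} fails}\;\big|\;\mathcal F_j\big).
\]
Markov's inequality and Lemmas \ref{lem:upper} and \ref{lem:insert} now give
\[
\PP_w\big(H_j(g)>\eta n/3\big)\le C_\eta\big(\delta+\PP(W_j<-\gamma h/4)\big).
\]

Since $W_j\le\ln\norm G$, we have $\E W_j^+\le2\delta h$. By telescoping, $\sum_{j=h}^{n-1}\E W_j\ge hnL_n-2Mh^2$. As $h\le\delta n$, it follows that
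\[
\sum_{j=h}^{n-1}\PP(W_j<-\gamma h/4)\le Cn(\delta+|L_n|).
\]
The letter $g_{j+1}$ is independent of $\mathcal F_j$. Thus \eqref{eq:jump} holds with
\[
a_n=C_\eta\,n\,\nu\{I\ge c_\eta n\}.
\]
The sum of these numbers over all scales is at most $C_\eta\int I\,d\nu\le C_\eta$.

\emph{Step 2: the probability of stopping.} Fix $j\le n$, and form $\xi$ at $x_j$ from the letters $g_{j+1},g_{j+2},\dots$. Put $\Delta=\ln\norm{P_j}-\ln|\xi P_j|\in[0,2Mn]$. Apply Lemma \ref{lem:cov} to the block $P_{j,2n}$, whose length lies in $[n,2n]$. Outside conditional probability $C\kappa$,
\[
\ln\norm{P_{2n}}\le\ln\norm{P_j}-\min(\Delta,\gamma n/2)+C\kappa n.
\]
We have $\min(\Delta,\gamma n/2)\ge\sigma\Delta$ with $\sigma=\gamma/(4M)$. All these quantities are $O(n)$, so
\[
2n\,\E(\Phi_{2n}\mid\mathcal F_j)\le(1-\sigma)j\Phi_j+\sigma X_j+C\kappa n.
\]

The bound $j\Phi_j\le2M\kappa n$ is trivial for $j\le\kappa n$. For $\kappa n<j\le n$ it fails with probability at most $\kappa^{-1}j^{-3}$, by Lemma \ref{lem:upper} and Markov's inequality. Since $n\ge\kappa^{-4}$, it holds for all $j\le n$ outside probability $1/n$.

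When this bound holds and $\tau\le n$, we obtain $\E(\Phi_{2n}\mid\mathcal F_{\min(\tau,n)})\le-\sigma\eta/8$. On the other hand, $\E\Phi_{2n}=L_{2n}\ge L_N\ge-\kappa$. Chebyshev's inequality, applied to this conditional expectation, gives
\begin{equation}\label{eq:stop}
\PP_w(\tau\le n)\le C\eta^{-2}V_{2n}+1/n.
\end{equation}

\emph{Step 3: further loss is unlikely.} Keep $j$ and $\xi$ as in Step 2, and let $Z$ be the corresponding variable $Z_{n-j}$. Then
\[
\ln\norm{P_n}\ge Z+\ln|\xi P_j|.
\]
We have $\E(|Z|\mid\mathcal F_j)\le C\kappa n$, by Lemma \ref{lem:cov} if $n-j\ge h$ and trivially otherwise. Integrating in $x$ and using \eqref{eq:conc}, we get
\[
\E\big((X_j-n\Phi_n)^+\;\big|\;\mathcal F_j\big)\le(\theta+C\kappa)n.
\]
So on the event $\{\tau=j,\ X_j\ge-2\eta n/3\}$, the conditional probability that $\Phi_n<-\eta$ is at most $3(\theta+C\kappa)/\eta$.

If $\tau\le n$ and $X_\tau<-2\eta n/3$, then a large jump has occurred. Combining these facts with \eqref{eq:jump} and \eqref{eq:stop},
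\[
\PP_w(\Phi_n<-\eta)\le\frac{3(\theta+C\kappa)}\eta\Big(C\eta^{-2}V_{2n}+\frac1n\Big)+a_n(\delta+|L_n|).
\]
This proves the proposition once $\theta$ and $\kappa$ are small.
\end{proof}

\section{Continuity of the Lyapunov exponents}\label{sec:cont}

We first show that the induction hypothesis passes to the next scale. Theorem \ref{thm:main} then follows by taking exterior powers.

\begin{proposition}\label{prop:step}
If $\beta$ is sufficiently small, then \eqref{eq:hyp} implies $L_{2N}\ge-\beta$.
\end{proposition}

\begin{proof}
Throughout, $n\ge n_1$ is a scale and all sums run over scales. Define
\[
c_n=\frac1{2n}\big(\ln\norm{P_{0,n}}+\ln\norm{P_{n,2n}}-\ln\norm{P_{0,2n}}\big)\in[0,2M],
\]
and put $\ell_n=\E c_n=L_n-L_{2n}$ and $s_n=\E c_n^2$.

The Avalanche Principle is of no use where $\bar u_n$ is far below zero, so we treat that region separately. Let $\chi$ be $0$ on $(-\infty,-\gamma/8]$, $1$ on $[-\gamma/16,\infty)$, and affine in between. Put
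\[
\ell_n'=\E\big(\chi(\bar u_n(x))c_n\big),\qquad e_n=\ell_n-\ell_n'+D_n+1/n.
\]
By the definition of $c_n$,
\begin{equation}\label{eq:mean}
\bar u_{2n}=\bar u_n-\E_wc_n+r_n,\qquad\text{where }\norm{r_n}_{L^1}\le D_n.
\end{equation}

\emph{Step 1: the errors $e_n$ are summable.} The function $\Psi(t)=\int_t^0(1-\chi)$ is convex and satisfies $0\le\Psi(t)\le Ct^2$. By convexity and \eqref{eq:mean},
\[
\int\Psi(\bar u_{2n})\,dx-\int\Psi(\bar u_n)\,dx\ge\ell_n-\ell_n'-D_n.
\]
Lemma \ref{lem:upper} and \eqref{eq:hyp} give $\norm{\bar u_N}_{L^1}\le5\beta$. So Lemma \ref{lem:bmo} yields $\int\Psi(\bar u_N)\le C\beta^{1+b}=C\delta$. Summing and using Lemma \ref{lem:drift}, we obtain
\begin{equation}\label{eq:errors}
\sum_{n_1\le n<N}e_n\le C\delta.
\end{equation}

\emph{Step 2: a recursion valid at every scale.} With $u_n'=n^{-1}\ln\norm{P_{n,2n}}$ we have
\[
u_{2n}-\bar u_n(x)=\frac{u_n-\bar u_n(x)}2+\frac{u_n'-\bar u_n(x_n)}2+\frac{\bar u_n(x_n)-\bar u_n(x)}2-c_n.
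\]
The first two terms are orthogonal, and their sum has mean square $V_n/2$. The left side has mean square at least $V_{2n}$. Hence
\begin{equation}\label{eq:var}
V_{2n}\le\tfrac34V_n+C(s_n+D_n).
\end{equation}

Next let $G_i=P_{(i-1)n,in}$, and consider the conditions
\begin{equation}\label{eq:apcond}
\begin{gathered}
\norm{G_i}\ge e^{-\gamma n/4},\qquad\norm{\wedge^2G_i}\le e^{-\gamma n}\qquad(1\le i\le4),\\
\norm{G_{i+1}G_i}\ge e^{-\gamma n/8}\norm{G_{i+1}}\norm{G_i}\qquad(1\le i\le3).
\end{gathered}
\end{equation}
Under these conditions Lemma \ref{lem:ap} gives
\begin{equation}\label{eq:halve}
c_{2n}\le\tfrac12\tilde c_n+1/n,
\end{equation}
where $\tilde c_n$ is $c_n$ computed from the pair $G_2,G_3$. By Chebyshev's inequality and Lemma \ref{lem:upper}, the probability that $\bar u_n(x_n)\ge-\gamma/8$ and \eqref{eq:apcond} fails is at most $C(V_n+s_n+D_n+1/n)$.

Since $\chi$ is nondecreasing and Lipschitz, and $c_n\ge0$, \eqref{eq:mean} shows that
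\[
\ell_{2n}'\le\E\big(\chi(\bar u_n(x_n))c_{2n}\big)+CD_n.
\]
By stationarity, $\E(\chi(\bar u_n(x_n))\tilde c_n)=\ell_n'$. So \eqref{eq:halve} gives
\begin{equation}\label{eq:loss}
\ell_{2n}'\le\tfrac12\ell_n'+C(V_n+s_n+e_n).
\end{equation}

Put $y_n=\ell_n'+C_0V_n$, where $C_0$ is a large constant. Then \eqref{eq:var} and \eqref{eq:loss} give
\begin{equation}\label{eq:rec}
y_{2n}\le\tfrac78y_n+C(s_n+e_n).
\end{equation}
Since $s_n\le2M\ell_n\le2M(y_n+e_n)$, we also have the crude bound
\begin{equation}\label{eq:crude}
y_{2n}\le C(y_n+e_n).
\end{equation}

\emph{Step 3: contraction at all but boundedly many scales.} Let $\eta\in(0,1)$ and $p_n=\PP_w(\Phi_n<-\eta)$, and take $\kappa$ small in terms of $\eta$. We have $\norm{u_n(\cdot,w)}_{L^1}=2\int u_n^+\,dx-\Phi_n$. By Lemma \ref{lem:upper} and Markov's inequality, this is at most $5\eta$ outside a set of words of probability $p_n+1/n$.

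For a fixed word, $c_n$ is a combination of three plurisubharmonic functions, associated with the word and its two halves. We apply Lemma \ref{lem:bmo} when all three have $L^1$ norm at most $5\eta$, and we use $c_n\le2M$ otherwise. This gives
\begin{equation}\label{eq:improve}
s_n\le C\eta^b\ell_n+C(p_n+p_{2n}+1/n).
\end{equation}

Call $n$ \emph{good} if the conclusion of Proposition \ref{prop:words} holds at both $n$ and $2n$. By \eqref{eq:crude}, $V_{2n}+V_{4n}\le C(y_n+e_n+e_{2n})$. So at a good scale, \eqref{eq:rec} and \eqref{eq:improve} give
\begin{align*}
y_{2n}\le{}&\big(\tfrac78+C\eta^b\big)y_n+C(e_n+e_{2n})\\
&+C(a_n+a_{2n})(\delta+|L_n|+|L_{2n}|).
\end{align*}
Here $C$ is independent of $\eta$. Fix $\eta$ so that $C\eta^b\le1/16$. This also fixes $\kappa$ and $C_\eta$, and from now on we absorb the latter in $C$.

\emph{Step 4: summation.} For $n_1\le n<N$ put
\[
z_n=\delta+16y_n+\sum_{n_1\le n'<n}y_{n'}.
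\]
By \eqref{eq:start} and Lemma \ref{lem:upper}, we have $\ell_{n_1}\le3\delta$ and $V_{n_1}\le M\,\E|u_{n_1}|\le5M\delta$. So $z_{n_1}\le C\delta$. By \eqref{eq:errors},
\begin{equation}\label{eq:Lz}
|L_n|+|L_{2n}|\le4\delta+2\sum_{n_1\le n'\le n}\ell_{n'}\le Cz_n.
\end{equation}
At a good scale, Step 3 therefore gives
\[
z_{2n}\le\big(1+C(a_n+a_{2n})\big)z_n+C(e_n+e_{2n}).
\]
At the other scales, of which there are at most $C$, \eqref{eq:crude} and \eqref{eq:errors} give $z_{2n}\le Cz_n$. Using $\sum a_n\le C$ and \eqref{eq:errors}, we conclude that $z_{N/2}\le C\delta$. By \eqref{eq:Lz},
\[
|L_{N/2}|+|L_N|\le C\delta.
\]

It follows that $\E|u_{N/2}|\le C\delta$ and $\ell_{N/2}\le C\delta$. By Markov's inequality and Lemma \ref{lem:upper}, \eqref{eq:apcond} holds for $n=N/2$ outside probability $C\delta$. Then \eqref{eq:halve} gives $\ell_N\le C\delta$. Hence
\[
L_{2N}\ge-C\delta=-C\beta^{1+b}.
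\]
The constant does not depend on $\beta$, so this is at least $-\beta$ when $\beta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume first \eqref{eq:gap}. Let $\beta$ be small and let $\nu$ be close to $\mu$ as in Section \ref{sec:words}. By \eqref{eq:start}, hypothesis \eqref{eq:hyp} holds for $N=2n_1$. By Proposition \ref{prop:step} it holds at all larger scales, so $\lambda_1(\nu)\ge-\beta$. Therefore
\begin{equation}\label{eq:lsc}
\liminf_i\lambda_1(\nu_i)\ge\lambda_1(\mu).
\end{equation}
Multiplying all matrices by $e^{-\lambda_1(\mu)}$, we see that \eqref{eq:lsc} holds whenever $\lambda_1(\mu)>\lambda_2(\mu)$.

Now let $\mu$ be any compactly supported ergodic law. Put $\Lambda_k=\lambda_1+\dots+\lambda_k$ and $\Lambda_0=0$. By subadditivity, the limit in \eqref{eq:def} is an infimum of continuous functions of the law. So
\[
\limsup_i\Lambda_k(\nu_i)\le\Lambda_k(\mu)\qquad\text{for every }k.
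\]
Convergence is immediate for $k=0$ and for $k=m$, since $\Lambda_m(\nu)=\iint\ln|\det A|\,dx\,d\nu$. If $\lambda_k(\mu)>\lambda_{k+1}(\mu)$, then the letters $(\omega,\wedge^kA)$ have a simple top exponent under $\mu$, equal to $\Lambda_k(\mu)$. In this case convergence follows from \eqref{eq:lsc}.

Any other $k$ lies between two consecutive indices $k'<k''$ of the kinds already treated. The sequence $\Lambda_j(\mu)$ is affine for $k'\le j\le k''$, while each sequence $\Lambda_j(\nu_i)$ is concave in $j$. Hence
\[
\liminf_i\Lambda_k(\nu_i)\ge\frac{k''-k}{k''-k'}\Lambda_{k'}(\mu)+\frac{k-k'}{k''-k'}\Lambda_{k''}(\mu)=\Lambda_k(\mu).
\]
Thus every $\Lambda_k$ converges, and so does every $\lambda_k=\Lambda_k-\Lambda_{k-1}$.
\end{proof}

\end{document}
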